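\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{applemma}{Lemma}[section]
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Mc}{\operatorname{Imm}_{\mathrm{mc}}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Met}{\operatorname{Met}}
\newcommand{\Mot}{\operatorname{Mot}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Mob}{\operatorname{Mob}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\ud}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}

\title[An $R$-transform for mean convex spheres]
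{An $R$-transform for Sobolev $H^2$-metrics on spaces of mean convex spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study spheres in $\R^3$ that have positive mean curvature $H$ and bound an immersed solid. Multiply the induced metric of such a sphere by $H^2$ and restore its area. We prove that this map is a diffeomorphism, modulo Euclidean motions, onto the space of \emph{all} Riemannian metrics on $S^2$. This is an analogue of Weyl's embedding theorem with no hypothesis on the curvature, and the inverse is given by a linear eigenvalue problem. The map is an $R$-transform for a family of reparameterization invariant $H^2$-type metrics, whose geodesics, distances and curvatures become explicit. On conformally parameterized spheres the metric is flat. It induces a non-degenerate distance on shapes, for which any two shapes are joined by an explicit minimizing geodesic. It also follows that the first Dirac eigenvalue of every Riemannian 2-sphere is simple, and that its eigenspinors have no zeros.
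\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article is about Riemannian metrics on spaces of closed surfaces in $\R^3$ whose geodesics can be written down. Shape analysis uses Riemannian metrics to interpolate between shapes, to measure their distance and to average them. The outcome should not depend on the parameterization, so the metric has to be invariant under diffeomorphisms. This makes the geodesic equation nonlinear and nonlocal, and one usually has to optimize numerically over paths and reparameterizations.

For curves there is a way around this. The square root velocity map \cite{SKJJ} and the related map of \cite{YMSM} turn certain first order metrics into flat $L^2$-metrics. Bauer, Bruveris and Michor \cite{BBM} constructed such isometries, called $R$-transforms, for metrics of second order. Their most favourable case is that of strictly convex open curves, where
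\[
c\mapsto\sqrt{|c'|}\,\big(2,4\kappa^{1/4}\big)
\]
is a diffeomorphism, modulo motions, onto the convex set of pairs of positive functions. Geodesics are then straight lines. For closed curves the image has codimension two, and the explicit formulas are lost.

For surfaces the best known candidate is the square root normal field \cite{JKKS}. It does not distinguish all shapes \cite{KM}, its image is not convex, and its inversion is ill-posed; see the discussion in \cite{HSKCB}. Sobolev metrics of higher order have since been implemented \cite{HSKCB}, and complete ones have been found \cite{BMW}, but no formulas for their geodesics are known. The obvious attempt, to use the two fundamental forms as coordinates, fails because the Gauss--Codazzi equations cut out a set of infinite codimension. For convex surfaces the solution of Weyl's problem \cite{Nir} allows one to use the first fundamental form alone, but it leaves the nonlinear constraint of positive Gauss curvature.

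We show that there is an $R$-transform with no constraint at all on a much larger class of closed surfaces. Let $\Mc$ be the space of immersions $f:S^2\to\R^3$ that have positive mean curvature $H$ and are \emph{Alexandrov embedded}, i.e., extend to an immersion of a compact solid. It contains all embedded mean convex spheres, for instance dumbbells with thin necks. With $g$ the induced metric, we set
\begin{equation}\label{R}
R(f)=\frac{A}{W}\,H^2g\,,\qquad A=\int_{S^2}\vol\,,\qquad W=\int_{S^2}H^2\vol\,.
\end{equation}

\begin{theorem*}
For every Riemannian metric $\gamma$ on $S^2$ there is an $f\in\Mc$ with $R(f)=\gamma$. It is unique up to Euclidean motions and depends smoothly on $\gamma$. It is obtained by integrating a quadratic expression in a first eigenspinor of the Dirac operator of $\gamma$.
\end{theorem*}

In Sect.~\ref{Sec:metric} we use $R$ to solve the geodesic equation for a family $G^\beta$ of invariant $H^2$-type metrics, which measure bending, shearing and change of area. In Sect.~\ref{Sec:flat} we restrict to conformal parameterizations, where the metric is flat and the image of $R$ is the convex cone of positive functions. For unparameterized surfaces this gives
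\[
\dist\big([f_0],[f_1]\big)=\min_{\varphi\in\Mob}\big\|q_0-(q_1\circ\varphi)\,|d\varphi|\big\|_{L^2(S^2)}\,,
\]
where $R(f_i)$ is $q_i^2$ times the round metric, and $\Mob$ is the six-dimensional M\"obius group. This distance separates shapes. Optimal registrations, minimizing geodesics and Fr\'echet means always exist and are smooth. The theorem itself is proved in Sect.~\ref{Sec:image}.

Several ingredients are known. Describing a surface by its conformal structure and the half-density $H\sqrt{\vol}$ goes back to Kamberov, Pedit and Pinkall \cite{KPP}. This description has been used numerically, with surfaces recovered from a Dirac eigenvalue problem \cite{CPS,YUIH}. The uniqueness part of the theorem is a consequence of an eigenvalue estimate of Hijazi and Montiel \cite{HM}. The geodesics of the $L^2$-metric on the space of metrics are due to \cite{FG,GM}.

The new part is existence. An eigenspinor always produces a surface, but a zero of the spinor is a branch point of the surface. Zeros were known to be absent for generic metrics \cite{Her}. In the related problem of prescribing $H$ itself, Anderson \cite{And} obtains solutions that may be branched. We prove that branch points cannot form in the limits that occur here, by slicing the enclosed solids with a small sphere and applying the Gauss--Bonnet theorem. To our knowledge the theorem, and its consequence for the Dirac operator in Cor.~\ref{cor:dirac}, have not appeared before.

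The results have limits. We treat neither higher genus nor mean curvature that changes sign. A geodesic between embedded spheres is only guaranteed to stay Alexandrov embedded. Like the flat metric of \cite{BBM}, our metrics are not geodesically complete.

\section{Background material and notation}

Smoothness in infinite dimensions is meant in the sense of \cite{KrM}: a map is smooth if it takes smooth curves to smooth curves.

\subsection{Notation}
The sphere $S^2$ is oriented and carries the round metric $\bar\gamma$ with area element $\mathrm d\mu$. We write $\Met$ for the space of smooth Riemannian metrics on $S^2$, and $\Diff$ for the group of orientation preserving diffeomorphisms. The subgroup $\Mob\subset\Diff$ consists of the conformal ones, and $\Mot=SO(3)\ltimes\R^3$.

An immersion $f:S^2\to\R^3$ has an induced metric $g$, an area element $\vol$, a Laplacian $\Delta=\dv\operatorname{grad}$ and a positive unit normal $\nu$. Our conventions are
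\[
\II=-\langle\nabla^2f,\nu\rangle\,,\qquad H=\tfrac12\tr_g\II\,,\qquad \Delta f=-2H\nu\,,
\]
so that the unit sphere has $H=1$.

\subsection{The manifold of mean convex spheres}
An immersion $f$ is \emph{Alexandrov embedded} if it extends to an orientation preserving immersion $F:\Omega\to\R^3$ of a compact, connected, oriented 3-manifold with oriented boundary $\partial\Omega=S^2$. We give $\Omega$ the flat metric induced by $F$. The normal $\nu$ then points out of $\Omega$. The space
\[
\Mc=\{f\in C^\infty(S^2,\R^3): f\text{ is an Alexandrov embedded immersion, }H>0\}
\]
is open in $C^\infty(S^2,\R^3)$ by Lem.~\ref{lem:collar}.

Fix $x_0\in S^2$ and a positive basis $v_1,v_2$ of $T_{x_0}S^2$. Each $\Mot$-orbit contains exactly one $f$ with
\[
f(x_0)=0\,,\qquad df(v_1)\in\R_{>0}\,e_1\,,\qquad df(v_2)\in\R e_1+\R_{>0}\,e_2\,.
\]
This identifies $\Mc/\Mot$ with an open subset of a closed linear subspace, and it gives a diffeomorphism $\Mc\cong\Mot\times(\Mc/\Mot)$.

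\subsection{Variational formulae}
A dot denotes the variation in the direction $h\in C^\infty(S^2,\R^3)$. We split $\dot g_{ij}=\langle\partial_ih,\partial_jf\rangle+\langle\partial_jh,\partial_if\rangle$ as
\[
\dot g=(\dv h)\,g+S_h\,,\qquad \tr_gS_h=0\,,
\]
and introduce the second order operator
\[
Bh=-\tfrac12\big(\langle\Delta h,\nu\rangle+H\dv h+\langle\II,S_h\rangle\big)\,.
\]

\begin{lemma}\label{lem:var}
The variation of $H\sqrt{\vol}$ is $(Bh)\sqrt{\vol}$. Moreover,
\[
\dot A=\int_{S^2}\dv h\,\vol\,,\qquad \dot W=2\int_{S^2}H\,Bh\,\vol\,.
\]
\end{lemma}

\begin{proof}
The variation of $\vol$ is $(\dv h)\vol$, and that of $\II$ is $-\langle\nabla^2h,\nu\rangle$. Hence
\[
\dot H=-\tfrac12\langle\Delta h,\nu\rangle-\tfrac12\langle\II,\dot g\rangle=Bh-\tfrac12H\dv h\,.\qedhere
\]
\end{proof}

\subsection{The spinor representation}\label{Sec:spinor}
Let $K^{1/2}$ be the square root of the canonical bundle of the Riemann sphere. A \emph{spinor} is a pair $\psi=(a,b)$ of smooth sections of $K^{1/2}$. In a holomorphic chart we identify them with their coefficients with respect to $\sqrt{dz}$. For a conformal metric $\gamma=e^{2\sigma}|dz|^2$, the system
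\begin{equation}\label{dirac}
\partial_{\bar z}a=U\bar b\,,\qquad \partial_{\bar z}b=-U\bar a\,,\qquad U=\tfrac12\lambda e^{\sigma}
\end{equation}
says that $(a,\bar b)$ is an eigenspinor of the Dirac operator of $\gamma$ with eigenvalue $\lambda$. If $\gamma=q^2\bar\gamma$ and $D$ is the Dirac operator of $\bar\gamma$, we write \eqref{dirac} as $D\psi=\lambda q\psi$. The operator $D$ is invertible, since $K^{1/2}$ has no nonzero holomorphic sections.

We denote the smallest positive eigenvalue by $\lambda_1(\gamma)$, and call the corresponding nonzero solutions \emph{first eigenspinors}. The quaternions act on the solutions of \eqref{dirac} by
\begin{equation}\label{quat}
(a,b)\mapsto(\alpha_1a+\alpha_2b,\;-\bar\alpha_2a+\bar\alpha_1b)\,,\qquad(\alpha_1,\alpha_2)\in\mathbb C^2\,.
\end{equation}
An eigenvalue is \emph{simple} if its eigenspace has quaternionic dimension one, that is, complex dimension two.

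The next lemma is classical; see \cite{Fri,Tai}.

\begin{lemma}\label{lem:weier}
Let $\psi=(a,b)$ solve \eqref{dirac} with $\lambda>0$. Then
\begin{equation}\label{weier}
d(f^1+if^2)=a^2\,dz-\bar b^2\,d\bar z\,,\qquad df^3=2\Re(ab\,dz)
\end{equation}
defines a smooth map $f=f_\psi:S^2\to\R^3$, up to a translation. Away from the zeros of $\psi$ it is a conformal immersion with
\[
g=(|a|^2+|b|^2)^2|dz|^2\,,\quad \nu=\frac{(-2a\bar b,\;|a|^2-|b|^2)}{|a|^2+|b|^2}\,,\quad H>0\,,\quad H^2g=\lambda^2\gamma\,.
\]
Every conformal immersion with $H>0$ and $H^2g=\lambda^2\gamma$ arises in this way. Under \eqref{quat} the map $f_\psi$ changes by a rotation and a dilation, and all of these occur.
\end{lemma}

To check the normalization, note that \eqref{dirac} makes the forms \eqref{weier} closed and gives $f_{z\bar z}=-U(|a|^2+|b|^2)\nu$. Thus $H(|a|^2+|b|^2)=2U$.

We shall rely on the following result.

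\begin{theorem}[Hijazi--Montiel {\cite[Thm.~1]{HM}}]\label{thm:HM}
Let $\Omega$ be a compact connected Riemannian spin 3-manifold with non-negative scalar curvature, whose boundary has induced metric $g$ and mean curvature $H>0$. Then the first non-negative Dirac eigenvalue of $(\partial\Omega,H^2g)$ is at least $1$. Equality holds if and only if $\Omega$ has a nonzero parallel spinor. In that case the eigenspace consists of the restrictions of the parallel spinors, multiplied by $H^{-1/2}$.
\end{theorem}

If $f\in\Mc$, then the solid $\Omega$ inherits from $\R^3$ a spin structure whose parallel spinors are the constants in $\mathbb C^2$. This gives the form in which we use the theorem.

\begin{corollary}\label{cor:HM}
If $f\in\Mc$, then $\lambda_1(H^2g)=1$, and this eigenvalue is simple. In particular, a conformal $f\in\Mc$ equals $f_\psi$ for a first eigenspinor $\psi$ of $R(f)$, and $\lambda_1(R(f))=\sqrt{W/A}$.
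\end{corollary}

\begin{remark*}
The argument of \cite{HM} is short in this case. Let $D_g$ be the Dirac operator of $g$, and suppose that $D_g\phi=\lambda H\phi$ with $\lambda>0$. Since $D_g$ exchanges the two chiral parts, $\int H|\phi_+|^2=\int H|\phi_-|^2$. There is a harmonic spinor $\Psi$ on $\Omega$ with $\Psi_+=\phi_+$ on the boundary. The spinorial Reilly formula gives
\begin{align*}
\int_\Omega|\nabla\Psi|^2&=\int_{\partial\Omega}\langle D_g\Psi,\Psi\rangle-H|\Psi|^2\\
&=(\lambda^2-1)\int_{\partial\Omega}H|\phi_-|^2-\int_{\partial\Omega}H|\Psi_--\lambda\phi_-|^2\,.
\end{align*}
So $\lambda\ge1$, and if $\lambda=1$, then $\Psi$ is constant with boundary value $\phi$.
\end{remark*}

\subsection{The $L^2$-metrics on $\Met$}\label{Sec:L2}
A metric $\gamma\in\Met$ is determined by its conformal class $c$ and by the positive function $q$ with $\vol_\gamma=q^2\ud\mu$. The conformal structures on $T_xS^2$ form a hyperbolic plane $\mathbb H_x$, in which $|\dot c|^2$ is one half of the squared norm of the trace-free part of $\dot\gamma$. The distance between the classes of two inner products is $\log K$, where $K^2\ge1$ is the ratio of the eigenvalues of one with respect to the other.

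For $\beta>0$ we equip $\Met$ with the $\Diff$-invariant metric
\begin{equation}\label{L2}
G^{L^2}_\gamma(\dot\gamma,\dot\gamma)=\int_{S^2}\dot q^2+\beta^2q^2|\dot c|^2\ud\mu\,.
\end{equation}
For $\beta=\frac12$ this is a multiple of Ebin's metric. The integrand is the metric of the Euclidean cone over $\mathbb H_x$, with distances in $\mathbb H_x$ scaled by $\beta$. Geodesics and curvature of \eqref{L2} are computed pointwise in these cones \cite{FG,GM}.

\section{An $H^2$-type metric with explicit geodesics}\label{Sec:metric}

\subsection{The metric}
For $\beta>0$ and $f\in\Mc$ consider
\begin{equation}\label{metric}
G^\beta_f(h,h)=\frac AW\int_{S^2}\Big(\Big(Bh-\frac{\dot W}{2W}H\Big)^2+\frac{\beta^2}2H^2|S_h|^2\Big)\vol+\frac{\dot A^2}{4A}\,.
\end{equation}
The three terms measure bending, shearing and change of area. The form is invariant under $\Diff$ and $\Mot$. Second derivatives of $h$ enter through the normal component $\langle\Delta h,\nu\rangle$. This corresponds to the term $\langle D_s^2h,n\rangle$ in the metrics for curves of \cite{BBM}.

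\subsection{The $R$-transform}
The map \eqref{R} is invariant under $\Mot$, and $R(f\circ\varphi)=\varphi^*R(f)$ for $\varphi\in\Diff$. The metric $R(f)$ has the same conformal class and the same area as $g$. The following theorem is our main result; it is proved in Sect.~\ref{Sec:image}.

\begin{theorem}\label{thm:main}
The $R$-transform
\[
R:\Mc/\Mot\to\Met
\]
is a diffeomorphism. For $\gamma$ in the conformal class of $\bar\gamma$, its inverse is $R^{-1}(\gamma)=f_\psi$, where $\psi=(a,b)$ is any first eigenspinor of $\gamma$ with
\begin{equation}\label{norm}
\int_{S^2}(|a|^2+|b|^2)^2\ud x\ud y=\Area(\gamma)\,,\qquad z=x+iy\,.
\end{equation}
\end{theorem}

By uniformization and equivariance this describes $R^{-1}$ on all of $\Met$. The theorem has two consequences outside shape analysis.

\begin{corollary}\label{cor:dirac}
For every Riemannian metric on $S^2$, the first positive Dirac eigenvalue is simple, and the first eigenspinors have no zeros.
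\end{corollary}

\begin{proof}
The metric equals $R(f)$ for some $f\in\Mc$. Simplicity follows from Cor.~\ref{cor:HM}, and the eigenspinors have no zeros because $f$ is an immersion.
\end{proof}

\begin{corollary}
The space $\Mc$ is diffeomorphic to $\Mot\times\Met$. In particular it is homotopy equivalent to $SO(3)$.
\end{corollary}

\begin{remark*}
Buzano, Haslhofer and Hershkovits \cite{BHH} proved, by mean curvature flow with surgery, that embedded mean convex spheres form a connected space. The corollary concerns the larger Alexandrov embedded class, and neither statement implies the other.

This class is the right one for Thm.~\ref{thm:main}. A thin capped tube around a self-crossing arc lies in $\Mc$, so its transform is not that of any embedding. On the other hand, each higher eigenspinor without zeros gives a further immersion with $H>0$ and the same transform.
\end{remark*}

\begin{theorem}\label{thm:isom}
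The form $G^\beta$ is a weak Riemannian metric on $\Mc/\Mot$, and
\[
R:(\Mc/\Mot,G^\beta)\to(\Met,G^{L^2})
\]
is an isometry.
\end{theorem}

\begin{proof}
Put $Q=H\sqrt{\vol/\mathrm d\mu}$, so that $\|Q\|_{L^2}^2=W$. The function $q$ belonging to $R(f)$ is $q=\sqrt A\,Q/\sqrt W$. The variation of the unit vector $Q/\sqrt W$ is orthogonal to it. Hence Lem.~\ref{lem:var} gives
\[
\int_{S^2}\dot q^2\ud\mu=\frac{\dot A^2}{4A}+\frac AW\int_{S^2}\Big(Bh-\frac{\dot W}{2W}H\Big)^2\vol\,.
\]
Moreover, $|\dot c|^2=\frac12|S_h|^2$ and $q^2\ud\mu=\frac AWH^2\vol$. So $G^\beta$ is the pullback of \eqref{L2}. It is positive definite on the quotient because $R$ is a diffeomorphism.
\end{proof}

\subsection{Geodesics and curvature}
Let $f_0,f_1\in\Mc$, and write $R(f_i)=(q_i,c_i)$. Let $K:S^2\to[1,\infty)$ be the conformal distortion between the two induced metrics, and put $\vartheta=\beta\log K$.

\begin{theorem}\label{thm:geod}
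If $\vartheta<\pi$ everywhere, then $f_0$ and $f_1$ are joined in $\Mc/\Mot$ by a unique minimizing geodesic. It is $f_t=R^{-1}(q_t,c_t)$, where
\[
\omega_t=(1-t)q_0+te^{i\vartheta}q_1\,,\qquad q_t=|\omega_t|\,,\qquad
c_t=\exp_{c_0}\Big(\frac{\arg\omega_t}{\vartheta}\,\exp_{c_0}^{-1}c_1\Big)\,,
\]
and $\exp$ is the exponential map of $\mathbb H_x$. The geodesic distance is given by
\[
\dist^{G^\beta}(f_0,f_1)^2=\int_{S^2}q_0^2+q_1^2-2q_0q_1\cos\vartheta\ud\mu\,.
\]
\end{theorem}

\begin{remark*}
For a given pair, the hypothesis holds for all small $\beta$. It holds for all $\beta$ if the two surfaces induce the same conformal structure. For $\beta=\frac12$, the distance formula is valid for every pair once $\vartheta$ is replaced by $\min(\vartheta,\pi)$. This follows from Thm.~\ref{thm:isom} and Clarke's formula for Ebin's metric \cite{Cla}.
\end{remark*}

\begin{proof}
Fix $x$. The part of the cone that lies over the segment from $c_0(x)$ to $c_1(x)$ is a flat sector of angle $\vartheta(x)<\pi$. The straight segment $\omega_t(x)$ in it is the unique minimizing geodesic of the cone between the two endpoints. Its squared length is the integrand above.

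Both $|\omega_t|$ and $\arg\omega_t/\vartheta$ are smooth even functions of $\vartheta\in(-\pi,\pi)$, and $\vartheta^2$ is smooth on $S^2$. So $(q_t,c_t)$ is a smooth path in $\Met$. The energy of any path in $\Met$ is the integral over $x$ of its pointwise energies. Hence this path is the unique minimizer of the energy. Now apply Thm.~\ref{thm:isom}.
\end{proof}

\begin{theorem}
The sectional curvature of the plane spanned by $G^\beta$-orthonormal vectors $h,k$ is
\[
-\frac{\beta^2(1+\beta^2)}4\,\frac AW\int_{S^2}H^2\big(|S_h|^2|S_k|^2-\langle S_h,S_k\rangle^2\big)\vol\;\le\;0\,.
\]
\end{theorem}

\begin{proof}
The base of the cone has curvature $-\beta^{-2}$, and the curvature tensor of a cone vanishes in the radial direction. The pointwise contribution is therefore $-(1+\beta^{-2})\beta^4q^2|\dot c_h\wedge\dot c_k|^2$. Integrate over $S^2$ and apply Thm.~\ref{thm:isom}.
\end{proof}

\section{A flat $H^2$-type metric}\label{Sec:flat}

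\subsection{The space of conformal parameterizations}
Let $\Conf\subset\Mc$ consist of those $f$ whose induced metric is conformal to $\bar\gamma$. Its tangent vectors satisfy $S_h=0$. So the restriction $G$ of $G^\beta$ to $\Conf$ does not depend on $\beta$. For $f\in\Conf$ we have $R(f)=q^2\bar\gamma$, and we regard $q$ as the transform of $f$. Theorems~\ref{thm:main} and \ref{thm:isom} give the following.

\begin{theorem}\label{thm:flat}
The map
\[
\Conf/\Mot\to C^\infty(S^2,\R_{>0})\,,\qquad f\mapsto q=\sqrt{\frac AW}\,H\sqrt{\frac{\vol}{\mathrm d\mu}}
\]
is a diffeomorphism and an isometry from $G$ to the flat $L^2(\mathrm d\mu)$-metric. Any two points of $\Conf/\Mot$ are joined by a unique minimizing geodesic, which corresponds to the segment $(1-t)q_0+tq_1$.
\end{theorem}

A geodesic ceases to exist exactly when the affine function $t\mapsto q_t$ acquires a zero.

\subsection{The space of shapes}
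Every surface has a conformal parameterization, which is unique up to $\Mob$. By Lem.~\ref{lem:unif}, every smooth path of surfaces can be parameterized conformally as well. Hence the shape space is
\[
\mathcal S=\Mc/(\Mot\times\Diff)=(\Conf/\Mot)/\Mob\,.
\]
We define the distance between two shapes as the infimum of the $G$-lengths of paths in $\Conf/\Mot$ that join a parameterization of the first to a parameterization of the second. Thus the competing paths are conformal at all times; this is not the quotient distance of $G^\beta$ by all of $\Diff$.

The group $\Mob$ acts on transforms by the linear $L^2$-isometries
\[
\varphi^*q=(q\circ\varphi)\,|d\varphi|\,,\qquad\text{where }\varphi^*\bar\gamma=|d\varphi|^2\bar\gamma\,.
\]

\begin{theorem}\label{thm:shape}
Let $f_0,f_1\in\Conf$ have the transforms $q_0,q_1$. Then
\[
\dist\big([f_0],[f_1]\big)=\min_{\varphi\in\Mob}\|q_0-\varphi^*q_1\|_{L^2}\,,
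\]
and the minimum is attained. The distance vanishes only if $[f_0]=[f_1]$. For any minimizer $\varphi$, the functions
\[
q_t=(1-t)q_0+t\varphi^*q_1\,,\qquad 0\le t\le1\,,
\]
are the transforms of a smooth path in $\Conf/\Mot$, which is a minimizing geodesic in $\mathcal S$.
\end{theorem}

\begin{proof}
By Thm.~\ref{thm:flat} the distance is the infimum of these norms. So we have to maximize the positive continuous function $\varphi\mapsto\langle q_0,\varphi^*q_1\rangle_{L^2}$.

Up to rotations on both sides, $\varphi$ is a dilation $z\mapsto sz$ with $s\ge1$, and then
\[
|d\varphi|=\frac{s(1+|z|^2)}{1+s^2|z|^2}\,.
\]
As $s\to\infty$, this tends to zero almost everywhere and stays bounded in $L^2$. So it tends to zero in $L^1$. Since $q_0$ and $q_1$ are bounded,
\begin{equation}\label{decay}
\langle q_0,\varphi^*q_1\rangle_{L^2}\to0\quad\text{as $\varphi$ leaves the compact subsets of }\Mob\,.
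\end{equation}
Hence the maximum is attained. If the distance is zero, then $q_0=\varphi^*q_1$, and the shapes agree by Thm.~\ref{thm:flat}. The last claim holds because $q_t$ is smooth and positive, and the length of this path equals the distance.
\end{proof}

\begin{corollary}
Any shapes $[f_1],\dots,[f_n]\in\mathcal S$ have a Fr\'echet mean, i.e., a minimizer in $\mathcal S$ of $\sum_i\dist(\,\cdot\,,[f_i])^2$. Its transform is $\frac1n\sum_i\varphi_i^*q_i$ for suitable $\varphi_i\in\Mob$.
\end{corollary}

\begin{proof}
For fixed $\varphi_i$, the sum $\sum_i\|q-\varphi_i^*q_i\|^2_{L^2}$ is least when $q$ is the average, which is smooth and positive. It remains to maximize $\sum_{i<j}\langle\varphi_i^*q_i,\varphi_j^*q_j\rangle_{L^2}$.

Choose a maximizing sequence along which each $\varphi_i\circ\varphi_j^{-1}$ either converges or leaves all compact sets. Convergence defines an equivalence relation on the indices. By \eqref{decay}, the terms with inequivalent indices tend to zero. In each class, compose all maps on the right with the inverse of one of them. This does not change the terms within a class, and the other terms remain positive. The new sequence is still maximizing, and it converges.
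\end{proof}

\section{The image of the $R$-transform}\label{Sec:image}

\subsection{The continuity method}
We first prove Thm.~\ref{thm:main}, assuming the following statement.

\begin{theorem}\label{thm:nobranch}
Let $\psi\not\equiv0$ solve \eqref{dirac} with $\lambda>0$. If $f_\psi$ is the limit in $C^\infty(S^2,\R^3)$ of a sequence $f_n\in\Mc$, then $\psi$ has no zeros.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By uniformization and equivariance, it is enough to prove injectivity and surjectivity for metrics $\gamma=q^2\bar\gamma$.

\emph{Injectivity.} Suppose that $R(f)=R(\tilde f)=\gamma$. Both immersions are conformal. By Cor.~\ref{cor:HM} they come from first eigenspinors of $\gamma$, and $\lambda_1(\gamma)$ is simple. By Lem.~\ref{lem:weier} they differ by a motion and a dilation. The dilation is trivial, because both surfaces have the area of $\gamma$.

\emph{Dependence on $q$.} The spinor $\psi$ solves $D\psi=\lambda q\psi$ if and only if $q^{1/2}\psi$ is an eigenvector with eigenvalue $1/\lambda$ of
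\[
T_q=q^{1/2}D^{-1}q^{1/2}\,.
\]
This operator is compact and self-adjoint on $L^2$, and its largest eigenvalue is $1/\lambda_1$. It depends smoothly on $q$ as a bounded operator on every Sobolev space. So $\lambda_1$ is continuous in $q$. If $\lambda_1$ is simple for some $q$, then it is simple for all nearby $q$, and the Riesz projection onto the eigenspace is smooth there. Applying this projection to a fixed eigenvector, we obtain first eigenspinors that depend smoothly on $q$ in $C^\infty$.

\emph{Surjectivity.} Put $q_t=1-t+tq$. Let $I$ be the set of all $t\in[0,1]$ for which some first eigenspinor $\psi$ of $q_t^2\bar\gamma$ has $f_\psi\in\Mc$. The unit sphere and Cor.~\ref{cor:HM} show that $0\in I$.

If $t\in I$, then $\lambda_1(q_t^2\bar\gamma)$ is simple by Cor.~\ref{cor:HM}. So $\psi$ extends to a smooth family of first eigenspinors for nearby parameters. Since $\Mc$ is open, $I$ is open.

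To see that $I$ is closed, let $t_n\in I$ converge to $t$. Let $\psi_n$ be the corresponding eigenspinors, normalized in $L^2$. The eigenvalues converge. By elliptic estimates, a subsequence of the $\psi_n$ converges smoothly to a first eigenspinor $\psi$ of $q_t^2\bar\gamma$. After translations, $f_n=f_{\psi_n}$ converges smoothly to $f=f_\psi$.

By Thm.~\ref{thm:nobranch}, $\psi$ has no zeros. So $f$ is an immersion with $H>0$. In particular, the principal curvatures of the $f_n$ are uniformly bounded, and their induced metrics are uniformly equivalent. Lemma~\ref{lem:collar}, applied to $f_n$ for large $n$, shows that $f$ is Alexandrov embedded. Thus $t\in I$.

It follows that $1\in I$. Then $\lambda_1(\gamma)$ is simple, so $f_\psi\in\Mc$ for every first eigenspinor $\psi$ of $\gamma$. Under the normalization \eqref{norm} we have $A=\Area(\gamma)$. From $H^2g=\lambda_1^2\gamma$ we get $W=\lambda_1^2A$, and hence $R(f_\psi)=\gamma$.

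\emph{Smoothness.} The map $R$ is clearly smooth. By Lem.~\ref{lem:unif}, a smooth curve in $\Met$ has the form $\varphi_t^*(q_t^2\bar\gamma)$, with $\varphi_t$ and $q_t$ smooth in $t$. We now know that $\lambda_1$ is always simple. So, locally in $t$, there is a smooth family $\psi_t$ of first eigenspinors of $q_t^2\bar\gamma$ that satisfy \eqref{norm}. The image of the curve under $R^{-1}$ is $f_{\psi_t}\circ\varphi_t$, which is smooth.
\end{proof}

\subsection{Branch points}
It remains to prove Thm.~\ref{thm:nobranch}. Throughout this subsection, $\psi=(a,b)\not\equiv0$ solves \eqref{dirac} with $\lambda>0$, and $f=f_\psi$. By strong unique continuation \cite{Aro}, $\psi$ vanishes at each point $p$ to a finite order $j(p)\ge0$. We put $k(p)=2j(p)+1$.

\begin{lemma}\label{lem:local}
Let $p\in S^2$ and $k=k(p)$. There are a holomorphic chart $z$ centred at $p$ and positively oriented Euclidean coordinates centred at $f(p)$, in which $\nu=e_3+O(|z|)$ and
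\begin{align*}
f^1+if^2&=\tfrac1kz^k+O(|z|^{k+1})\,,\\
f^3&=\Re(b_*z^{k+1})-\delta\,|z|^{k+1}+O(|z|^{k+2})\,,
\end{align*}
with $b_*\in\mathbb C$ and $\delta>0$.
\end{lemma}

\begin{proof}
Let $j=j(p)$. By \eqref{dirac}, the Taylor terms of degree $j$ of $a$ and $b$ are holomorphic. After applying a unit quaternion \eqref{quat} and rescaling $z$, we may assume that $a=z^j+O(|z|^{j+1})$ and $b=O(|z|^{j+1})$. The second equation in \eqref{dirac} then gives
\[
b=b_1z^{j+1}-\frac{U(0)}{j+1}\,\bar z^{j+1}+O(|z|^{j+2})
\]
for some $b_1\in\mathbb C$. Insert this into \eqref{weier} and into the formula for $\nu$. The claim follows with $b_*=b_1/(j+1)$ and $\delta=U(0)/(j+1)^2$.
\end{proof}

The sign of $\delta$ is where mean convexity enters. It says that $f$ bends, on average, towards the inside, even at a branch point. We translate this into a statement about curves on small spheres.

On the unit sphere, choose a pair of poles, with longitude $\phi$ and height $\zeta\in[-1,1]$. We call a smooth closed curve a \emph{low $k$-fold equator} if, with respect to these poles,
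\begin{equation}\label{low}
d\phi>0\,,\qquad\oint d\phi=2\pi k\,,\qquad|\zeta|<\tfrac12\,,\qquad\oint\zeta\,d\phi<0\,.
\end{equation}
These conditions are open in the $C^1$-topology.

\begin{lemma}\label{lem:curve}
In the coordinates of Lem.~\ref{lem:local}, the following holds on a fixed small disc around $p$, for all sufficiently small $r>0$. The level set $\{|f|=r\}$ is regular and consists of one closed curve. Its image under $f/r$ is a low $k$-fold equator with north pole $e_3$. As $r\to0$, the height $\zeta$ tends to $0$ and $\nu$ tends to $e_3$, uniformly along this curve.
\end{lemma}

\begin{proof}
Write $z=se^{i\theta}$. The remainders in Lem.~\ref{lem:local} are Taylor remainders of smooth functions, so they may be differentiated. This gives
\[
|f|=\tfrac1ks^k(1+O(s))\,,\qquad\partial_s|f|=s^{k-1}(1+O(s))\,,\qquad\partial_\theta|f|=O(s^{k+1})\,.
\]
Hence the level set is a graph $s=s(\theta)$. With $s_0=(kr)^{1/k}$ we have $s(\theta)=s_0+O(s_0^2)$ and $s'(\theta)=O(s_0^2)$.

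Along this curve, $\phi=\arg(f^1+if^2)$ increases by $2\pi k$ in total, and $d\phi/d\theta=k+O(s_0)$. Also $\zeta=f^3/r=O(s_0)$. The term $\Re(b_*z^{k+1})$ has mean zero on circles, so
\[
\oint\zeta\,d\phi=\frac kr\Big(-2\pi\delta\,s_0^{k+1}+O(s_0^{k+2})\Big)\,.
\]
This is negative for small $r$.
\end{proof}

\begin{lemma}\label{lem:GB}
Let $\Sigma$ be a compact connected surface with non-empty boundary, immersed into the unit sphere. Assume that each boundary curve is a low $k$-fold equator, and that near this curve $\Sigma$ lies on its southern side. Here $k$ and the poles may depend on the curve. Then there is only one boundary curve, and it has $k=1$.
\end{lemma}

\begin{proof}
Give $\Sigma$ the induced metric, which has curvature $1$, and the induced orientation. We first compute the total geodesic curvature of a boundary curve $\Gamma$, taken with respect to the southern side.

The curve $\Gamma$ lifts to an embedded curve in the $k$-fold cover of the sphere without its poles. Apply the Gauss--Bonnet theorem to the annulus between this lift and a parallel, and let the parallel shrink to the south pole. The area of the annulus tends to $\oint(1+\zeta)\,d\phi$, and the contribution of the parallel tends to $-2\pi k$. Therefore
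\[
\int_\Gamma\kappa_g\ud s=2\pi k-\oint(1+\zeta)\,d\phi=-\oint\zeta\,d\phi>0\,.
\]

The Gauss--Bonnet theorem for $\Sigma$ now gives
\[
2\pi\chi(\Sigma)=\Area(\Sigma)+\int_{\partial\Sigma}\kappa_g\ud s>\Area(\Sigma)>0\,.
\]
So $\Sigma$ is a disc, it has one boundary curve, and $\Area(\Sigma)<2\pi$.

The number of preimages under the immersion is constant on each of the caps $\{\zeta>\frac12\}$ and $\{\zeta<-\frac12\}$, since the boundary curve avoids them. The value on the southern cap exceeds the value on the northern cap by the winding number $k$. The southern cap has area $\pi$. Hence $k\pi\le\Area(\Sigma)<2\pi$, and $k=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nobranch}]
Fix $p\in S^2$, and translate so that $f(p)=0$. By Lem.~\ref{lem:local}, the set $f^{-1}(0)$ is discrete. So it consists of finitely many points $p=p_1,\dots,p_N$.

Outside small discs around these points, $|f|$ is bounded away from zero. So we can fix $r>0$ such that $r$ is a regular value of $|f|$, and $\{|f|=r\}$ consists of the $N$ curves given by Lem.~\ref{lem:curve}. The $i$-th curve is mapped by $f/r$ to a low $k(p_i)$-fold equator, with respect to a north pole that depends on $i$. For small $r$, the normal $\nu$ along this curve is as close as we like to the unit vector that points north along the meridian.

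Since $f_n\to f$ smoothly and $r$ is a regular value, the level sets $\{|f_n|=r\}$ converge smoothly to $\{|f|=r\}$. Hence the same statements hold for $f_n$ when $n$ is large. Fix such an $n$, and let $F_n:\Omega_n\to\R^3$ be an immersed solid bounded by $f_n$.

The value $r$ is regular for $|F_n|$, because $F_n$ is a local diffeomorphism, and it is regular for $|f_n|$ on the boundary. So the slice
\[
\{|F_n|=r\}\subset\Omega_n
\]
is a compact surface with boundary $\{|f_n|=r\}$. The map $F_n/r$ immerses it into the unit sphere. The outer conormal of the slice is a positive multiple of the tangential projection of the outer normal of $\Omega_n$. It therefore has a positive component to the north. Thus the slice lies on the southern side of each of its boundary curves.

Let $\Sigma$ be the component of the slice that contains the curve around $p$. Lemma~\ref{lem:GB} applies to $\Sigma$ and gives $k(p)=1$. This means that $\psi(p)\ne0$.
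\end{proof}

\appendix

\section{Collars of mean convex boundaries}

The main step in the next proof is a known form of Blaschke's rolling theorem; compare \cite{How}.

\begin{applemma}\label{lem:collar}
There is an absolute constant $\varepsilon>0$ with the following property. Let $f\in\Mc$ have principal curvatures $|\kappa_i|\le\Lambda$. Then every smooth map $\tilde f:S^2\to\R^3$ with
\[
\Lambda|\tilde f-f|+|d\tilde f-df|_g\le\varepsilon
\]
is an Alexandrov embedded immersion.
\end{applemma}

\begin{proof}
Let $F:\Omega\to\R^3$ be an immersed solid bounded by $f$. Let $E(x,t)\in\Omega$ be the point at time $t$ on the inner normal geodesic from $x\in\partial\Omega$. Then $F(E(x,t))=f(x)-t\nu(x)$. So $E$ is a local diffeomorphism wherever it is defined with $t<1/\Lambda$.

Let $\tau\in(0,1/\Lambda]$ be maximal such that $E$ is defined and injective on $S^2\times[0,\tau)$. We claim that $\tau=1/\Lambda$, and suppose otherwise.

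By compactness, $E$ extends to $t=\tau$. No point $E(x,\tau)$ lies on $\partial\Omega$, since the geodesic would then have re-entered a thin collar of the boundary. So $E$ is defined slightly beyond $\tau$. By maximality and compactness, it is not injective on $S^2\times[0,\tau]$. Since $E$ is open and injective for $t<\tau$, it follows that $E(x,\tau)=E(y,\tau)$ for some $x\ne y$.

Consider the pieces of the parallel surface $E(\cdot,\tau)$ near $x$ and near $y$. The regions $t<\tau$ behind them are disjoint. So the two pieces are tangent at their common point, with opposite normals. We can write them as graphs $u_x\le u_y$ over the common tangent plane, with $t$ increasing upwards for $u_x$ and downwards for $u_y$.

Their principal curvatures are $\kappa_i/(1-\tau\kappa_i)\ge\kappa_i$, so both have positive mean curvature. This means that $\Delta u_x>0>\Delta u_y$ at the point of contact. But $u_y-u_x$ has a minimum there. This contradiction proves the claim.

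Now fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ near $0$ and is supported in $[0,\frac12)$. Put $\tilde F=F$ outside the collar, and
\[
\tilde F(E(x,t))=f(x)-t\nu(x)+\chi(\Lambda t)\,\big(\tilde f(x)-f(x)\big)\,.
\]
For $t\le1/(2\Lambda)$, the singular values of the differential of $f-t\nu$ with respect to $g+dt^2$ are at least $\frac12$. The differential of the last term has norm at most $\varepsilon(1+\max|\chi'|)$. For small $\varepsilon$, the map $\tilde F$ is therefore an orientation preserving immersion that extends $\tilde f$.
\end{proof}

\section{Uniformization with a parameter}

The following fact is standard, and we include its proof for completeness.

\begin{applemma}\label{lem:unif}
For every smooth curve $\gamma_t$ in $\Met$ there is a smooth curve $\varphi_t$ in $\Diff$ such that $\varphi_t^*\gamma_t$ is conformal to $\bar\gamma$ for all $t$.
\end{applemma}

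\begin{proof}
The uniformization theorem provides $\varphi_0$. Consider the elliptic operator that sends a vector field $X$ to the trace-free part of $\mathcal L_X\gamma_t$. It is onto, because $S^2$ has no nonzero holomorphic quadratic differentials. Its kernel consists of the holomorphic vector fields.

So it becomes an isomorphism when restricted to the vector fields that vanish at three given points, and its inverse depends smoothly on $t$. Hence there is a smooth family $X_t$ such that $\partial_t\gamma_t+\mathcal L_{X_t}\gamma_t$ is a pointwise multiple of $\gamma_t$. Let $\varphi_t$ solve $\partial_t\varphi_t=X_t\circ\varphi_t$. Then the conformal class of $\varphi_t^*\gamma_t$ is constant.
\end{proof}

\end{document}
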